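\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remintro}{Remark}
\newcommand{\cF}{\mathscr F}\newcommand{\cD}{\mathscr D}\newcommand{\cR}{\mathscr R}
\newcommand{\cL}{\mathscr L}\newcommand{\cO}{\mathscr O}\newcommand{\cC}{\mathscr C}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\NN}{\mathbb N}\newcommand{\FF}{\mathbb F}
\newcommand{\ba}{\mathbf a}\newcommand{\be}{\mathbf e}
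\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Finite generation and its failure on the $D$-tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laza and O'Grady predicted the behavior of the models $\Proj R(\cF(N),\lambda+\beta\Delta(N))$ of the locally symmetric varieties attached to $D$ lattices, and expected finite generation for far more general Heegner divisors. We determine how far their statement extends to divisors supported on the branch divisor. For $N\ge23$, the ring attached to such an effective divisor is finitely generated if and only if the nodal divisor is not a component. On the positive side we obtain, for all $N\ge15$, finitely generated multigraded rings together with all their walls; the original prediction is the restriction to a ray. On the negative side, finite generation fails arbitrarily close to the Hodge bundle precisely when $N\ge21$. The failure is caused by a Salem isometry of $I_{1,20}$.
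\end{abstract}
\maketitle

\section*{Introduction}
Let $\cF$ be a locally symmetric variety of Type IV, with Hodge bundle $\lambda$, and let $\Delta$ be an effective combination of Heegner divisors. The ring of sections $R(\cF,\lambda+\Delta)$ consists of automorphic forms with bounded poles along $\Delta$. Building on Looijenga \cite{Loo03}, Laza and O'Grady \cite{LO19} proposed to connect Baily--Borel and GIT compactifications through the $\Proj$ of such rings. They studied the $D$-tower, whose $N$-th member $\cF(N)$ is attached to $U^2\oplus D_{N-2}$. For $N=18,19,20$ one gets the period spaces of hyperelliptic quartics, of quartic $K3$ surfaces, and of double EPW sextics up to duality.

The variety $\cF(N)$ carries a hyperelliptic, a unigonal and a nodal divisor $H_h,H_u,H_n$. We write $\Delta_h,\Delta_u,\Delta_n$ for the multiples whose pull-backs to the period domain are reduced, and $d\in\{0,\dots,7\}$ for the residue of $N-2$ modulo $8$. The boundary $\Delta(N)$ of \cite{LO19} is $\Delta_h+\Delta_u$ if $d\in\{1,2\}$, and $\Delta_h$ otherwise. The branch divisor of the period domain over $\cF(N)$ consists of $H_n$ and the support of $\Delta(N)$. The main prediction of \cite[\S5.1]{LO19} says that for $N\ge15$ and $\beta\in[0,1]\cap\QQ$ the rings $R(\cF(N),\lambda+\beta\Delta(N))$ are finitely generated, and that the walls are the values $\beta=1/k$ with $k$ in
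\[
J_N:=\{1,2,\dots,N-12\}\cup\{N-10\}.
\]
It also names the centers of the flips.

The case $N=18$ was proved by Laza and O'Grady \cite{LO21} using VGIT. The case $N=19$ was proved by Ascher, DeVleming and Liu \cite{ADL} using K-moduli, with independent coefficients for $\Delta_h$ and $\Delta_u$. Both proofs depend on a modular interpretation, and \cite{ADL} records $N=20$ as open. Laza and O'Grady further expected finite generation for general Type IV varieties and Heegner divisors \cite[Introduction]{LO19}.

We let the boundary vary. Our first result gives the chamber decomposition of the cone spanned by $\lambda$ and the components of $\Delta(N)$ for every $N\ge15$. It also covers the non-reflective unigonal divisors with $d\in\{3,4\}$.

\begin{thmA}
Let $N\ge15$.
\begin{enumerate}
\item The ring $\bigoplus_{m\in\ZZ,\,p\ge0}H^0(\cF(N),m\lambda+p\Delta_h)$ is finitely generated. The walls for $\lambda+a\Delta_h$, $a>0$, are given by $ka=1$, $k\in J_N$.
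\item Let $1\le d\le4$. The ring $\bigoplus_{m\in\ZZ,\,p,q\ge0}H^0(\cF(N),m\lambda+p\Delta_h+q\Delta_u)$ is finitely generated. The walls for $\lambda+a\Delta_h+b\Delta_u$, $a,b>0$, are the lines $ka=1$, $k\in J_N$, and the following ones:
\[
\begin{array}{c|l}
d=1&b=1\\
d=2&b=1,\quad 2a+2b=1\\
d=3&b=1,\quad a+2b=1,\quad 3a+4b=1\\
d=4&kb=1\ (k\in J_N),\quad a+2b=1,\quad 2a+4b=1,\quad 4a+8b=1.
\end{array}
\]
\end{enumerate}
\end{thmA}

The stable base loci and the centers are determined in Subsection~\ref{ss:proofA}. On the ray $\lambda+\beta\Delta(N)$ they are the predicted ones. The remaining component of the branch divisor behaves in the opposite way.

\begin{thmB}
Let $\Delta=a\Delta_h+b\Delta_u+c\Delta_n$, with rational $a,b\ge0$ and $c>0$. The ring $R(\cF(N),\lambda+\Delta)$ is not finitely generated in each of the following cases:
\begin{enumerate}
\item $N\ge26$;
\item $23\le N\le25$ and $b=0$;
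\item $N\in\{21,22\}$, $b=0$ and $a>0$.
\end{enumerate}
\end{thmB}

Thus the general expectation is false already on the $D$-tower, and the Cox ring of $\cF(N)$ is not finitely generated for $N\ge21$. We deduce two sharp statements.

\begin{corC}
\begin{enumerate}
\item Let $N\ge23$, and let $\Delta$ be an effective $\QQ$-divisor supported on the branch divisor of $\cF(N)$. Then $R(\cF(N),\lambda+\Delta)$ is finitely generated if and only if $H_n$ is not a component of $\Delta$.
\item Let $N\ge3$. The following holds if and only if $N\le20$: for every $\QQ$-divisor $\Delta$ on $\cF(N)$, the ring $R(\cF(N),\lambda+\epsilon\Delta)$ is finitely generated for all sufficiently small rational $\epsilon>0$.
\end{enumerate}
\end{corC}

\begin{remintro}
Theorem B does not conflict with the finite generation of log canonical rings. Sections are taken on the open variety $\cF(N)$, and they may have poles along the boundary of a toroidal compactification.
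\end{remintro}

\subsection*{Structure of the paper}
Section~\ref{s:lat} describes the $D$-tower in terms of odd unimodular lattices. Section~\ref{s:crit} gives a criterion for finite generation on any Type IV variety. It combines Looijenga's Poincar\'e series \cite{Loo03} with induction by restriction to divisors. The latter is a familiar device (see \cite{CL}), which Wang and Williams \cite{WW} applied to Koecher's principle for meromorphic forms. On the $D$-tower the criterion requires one more section. In Section~\ref{s:pos} we obtain it by removing unwanted poles from a Borcherds product. Section~\ref{s:neg} proves Theorem B and Corollary C. Finite generation would make a certain cone of valuations at a cusp locally rational polyhedral, and we use Borcherds' polyhedron in hyperbolic $21$-space \cite{Bor87,DK} to show that it is not.

\subsection*{Future work}
We do not decide finite generation when $b>0$, $c=0$ and $d\in\{5,6,7\}$, nor for $21\le N\le25$ and $c>0$ beyond the cases of Theorem B. We also do not know whether the whole Cox ring of $\cF(N)$ is finitely generated for $11\le N\le20$.

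\section{$D$ lattices and odd unimodular lattices}\label{s:lat}
\subsection{Set up}
Let $L=I_{2,N}$ be the odd unimodular lattice of signature $(2,N)$. Its even sublattice is $\Lambda=U^2\oplus D_{N-2}$, with discriminant group $\{0,\xi,\zeta,\zeta'\}$, where $L/\Lambda=\{0,\xi\}$. The union of the cosets $\zeta,\zeta'$ is the set of vectors $\chi/2$ with $\chi\in L$ \emph{characteristic}, i.e.\ $(\chi,v)\equiv v^2\pmod2$ for all $v\in L$. One has $\chi^2\equiv-d\pmod 8$.

The group of \cite{LO19} is the stabilizer of $\xi$ in $O^+(\Lambda)$, that is, $\Gamma=O^+(L)$. Thus $\cF(N)=\Gamma\backslash\cD$, where $\cD$ is the Type IV domain of $L$. The definitions of \cite[\S1.3]{LO19} read as follows. For $v\in L$, the hyperplane $v^\perp\cap\cD$ is \emph{hyperelliptic} (resp.\ \emph{nodal}) if $v$ is not characteristic and $v^2=-1$ (resp.\ $-2$). It is \emph{unigonal} if $v$ is characteristic and $v^2=-d<0$. We have $\Delta_h=H_h/2$ and $\Delta_n=H_n/2$, while $\Delta_u$ is $H_u/2$ for $d\in\{1,2\}$ and $H_u$ otherwise. We keep the notation $f_{M,N}\colon\cF(M)\to\cF(N)$ for the map given by $I_{2,M}\subset I_{2,N}$.

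For any Type IV variety $\cF=\Gamma\backslash\cD$ of dimension at least $3$, let $A$ be the ring of automorphic forms, so that $\cF^*=\Proj A$ is the Baily--Borel compactification. The quotient by $\Gamma$ of the punctured cone over $\cD$ is an open subset $\widehat\cF\subset\Spec A$, whose complement has dimension at most $2$. If $\Delta$ pulls back to a reduced hyperplane arrangement, the sections of $m\lambda+p\Delta$ are the $\Gamma$-invariant meromorphic functions on the cone, homogeneous of degree $-m$, with poles of order at most $p$ along the arrangement and no other poles. They are algebraic by Koecher's principle.

\subsection{Intersections of hyperplanes}
For $x\in\cD$, let $k(x)$ and $u(x)$ be the numbers of hyperelliptic and of unigonal hyperplanes through $x$. Let $H_h^{(k)}\subset\cF(N)$ be the locus $k(x)\ge k$.

\begin{lemma}\label{l:lat}
Let $e_1^\perp,\dots,e_k^\perp$ be the hyperelliptic hyperplanes through $x$.
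\begin{enumerate}
\item The $e_i$ are pairwise orthogonal. Every characteristic $\chi\perp x$ has the form $\sum n_ie_i+\chi'$, with all $n_i$ odd and $\chi'$ characteristic in $\langle e_1,\dots,e_k\rangle^\perp$. Moreover $-\chi^2\ge k$, and $(\chi')^2\ne-1$ if $k\ge1$.
\item For $d\le 3$, the values of $(k(x),u(x))$ with $u(x)>0$ are $(0,1)$ if $d=1$; $(0,1),(2,2)$ if $d=2$; and $(0,1),(1,2),(3,4)$ if $d=3$.
\item For $d=4$, the values with $k(x),u(x)>0$ are $(1,2),(2,4),(4,8)$. If $k(x)=0$, the vectors $\chi/2$ defining unigonal hyperplanes through $x$ all lie in the same coset of $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lattice $L\cap x^\perp$ is negative definite. This gives (1), since $(\chi')^2=-1$ would give a further hyperelliptic hyperplane through $x$.

Now let $\chi^2=-d$ with $1\le d\le4$. Then $n_i=\pm1$ and $(\chi')^2=k-d$. Two non-proportional choices $\chi'_1,\chi'_2$ give non-zero orthogonal lattice vectors $(\chi'_1\pm\chi'_2)/2$ whose squares add up to $k-d$. If $d-k\le3$, one of them defines a further hyperelliptic hyperplane, which is absurd. The same happens if $d=4$, $k=0$ and the cosets are different, because then both squares are odd. So for $d-k\le3$ the vector $\chi'$ is unique up to sign. Hence $u(x)=2^k$ if $k<d$, and $u(x)=2^{k-1}$ if $k=d$. The case $k=d-1\ge1$ is excluded by (1), and $k=d=1$ is excluded because $e_1$ is not characteristic. The remaining values occur: write $L=\mathrm{II}_{2,N-d}\oplus\langle e_1,\dots,e_d\rangle$, and take $x$ very general among the points orthogonal to $e_1,\dots,e_k$ and to $e_1+\dots+e_d$.
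\end{proof}

\section{A criterion for finite generation}\label{s:crit}
\subsection{Statement of the criterion}
Let $\cF$ be any Type IV variety of dimension at least $3$, and let $\Delta_1,\dots,\Delta_r$ be effective $\QQ$-divisors on it. Let $\ell>0$ be an integer such that $\ell\lambda$ and the $\ell\Delta_i$ are Cartier.

\begin{definition}
A \emph{ladder} for $\Delta_i$ is a finite sequence of sections $s_{ij}\in H^0(\cF,\ell(w_{ij}\lambda+\Delta_i))$ without common zeros, where $0=w_{i0}\le w_{i1}\le\cdots$ are integers and $s_{i0}$ is the tautological section. We call $s_{ij}$ a \emph{rung} of \emph{slope} $w_{ij}$. We let $w_i(x)$ be the slope of the first rung which does not vanish at $x\in\cF$.

Given a ladder for each $i$, \emph{strata} are defined recursively. First, $\cF$ is a stratum. If $Z$ is a stratum and $s$ is the first rung of some ladder not vanishing identically on $Z$, the irreducible components of $Z\cap\{s=0\}$ are strata. The ladders are \emph{admissible} if every stratum has dimension at least $3$, and at most two rungs altogether have the same slope as their predecessor.
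\end{definition}

For $\ba\in\QQ_{>0}^r$ put
\[
D_\ba=\lambda+\sum a_i\Delta_i,\qquad \cF_\ba=\Proj R(\cF,D_\ba),\qquad t_\ba(x)=\sum a_iw_i(x).
\]

\begin{theorem}\label{t:crit}
Suppose that $\Delta_1,\dots,\Delta_r$ have admissible ladders.
\begin{enumerate}
\item The ring $\bigoplus_{m\in\ZZ,\,p\in\NN^r}H^0(\cF,m\lambda+\sum p_i\Delta_i)$ is finitely generated.
\item The stable base locus of $D_\ba$ is $\{t_\ba>1\}$. The map $\cF\dashrightarrow\cF_\ba$ is an open immersion on $\{t_\ba<1\}$.
\item The walls are exactly the hyperplanes $\{\ba\mid t_\ba(x)=1\}$, for $x\in\cF$. That is, $\cF_\ba$ is constant on each component of their complement, and the stable base locus changes across each of them.
\item For $\ba$ on a wall and $0<\epsilon\ll1$ there are birational morphisms $\pi_\pm\colon\cF_{(1\pm\epsilon)\ba}\to\cF_\ba$. The exceptional locus of $\pi_-$ is the strict transform of $\{t_\ba=1\}$, and $\pi_+$ contracts no divisor. If $\{t_\ba=1\}$ has codimension at least $2$, they form a flip.
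\end{enumerate}
\end{theorem}

\subsection{Proof of the criterion}
Let $\cL_i$ be the pull-back of $\cO(\ell\Delta_i)$ to $\widehat\cF$, and put $\cL^p=\bigotimes\cL_i^{p_i}$. The ring $\cR=\bigoplus_{p\in\NN^r}H^0(\widehat\cF,\cL^p)$ is a Veronese subring of finite index in the domain appearing in (1). Hence (1) follows from the next result.

\begin{proposition}\label{p:finite}
The ring $\cR$ is a finite module over $A[s_{ij}]$. Moreover, let $y\in\Spec\cR$ be a closed point at which each ladder has a non-zero rung. Then there is a stratum $Z$ with the following properties: every element of $\cR$ vanishing on $Z$ vanishes at $y$; and in each ladder, the first rung non-zero at $y$ is the first rung not identically zero on $Z$.
\end{proposition}
\begin{proof}
For a stratum $Z$, let $\widehat Z\subset\widehat\cF$ be the cone over it and $Z^\nu$ the normalization of $\widehat Z$. For $I\subset\{1,\dots,r\}$ put $\cR_I(Z)=\bigoplus_{p\in\NN^I}H^0(Z^\nu,\cL^p)$. This is an $\cR$-algebra, the degrees outside $\NN^I$ acting as zero. We show that it is finite over $A[s_{ij}]$, by induction on $\dim Z+|I|$.

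Since $\dim Z\ge3$, the cone $\widehat Z$ has complement of codimension at least $2$ in its closure in $\Spec A$. So $\cO(Z^\nu)$ is finite over $A$, which settles $I=\varnothing$.

Otherwise choose $i\in I$. Let $s$ be the first rung of the $i$-th ladder not identically zero on $Z$, and let $T\subset Z^\nu$ be its divisor. There is an exact sequence
\begin{equation}\label{e:dev}
0\to\mathscr Q\to\cR_I(Z)/(s)\to\cR_{I\setminus\{i\}}(Z)\to0,
\end{equation}
where $\mathscr Q$ is the part with $p_i\ge1$. It embeds in $\bigoplus_{p\in\NN^I}H^0(T,\cL^p)$. Write $T=T_1+\dots+T_n$ as a sum of prime divisors, with repetitions. The sheaves $\cO(-T_1-\dots-T_j)$ filter $\cO_T$, and each successive quotient pushes forward to a torsion-free coherent sheaf on $\widehat{Z'}$, for a stratum $Z'\subsetneq Z$. As $\widehat{Z'}$ is quasi-affine, such a sheaf embeds in a free one. Therefore $\mathscr Q$ has a finite filtration whose quotients are submodules of finite sums of modules $\cR_I(Z')$. By induction and Noetherianity, $\cR_I(Z)/(s)$ is finite. Lifts of homogeneous generators generate $\cR_I(Z)$, by induction on $p_i$.

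For the second assertion let $I=\{1,\dots,r\}$. The support of the finite $\cR$-algebra $\cR_I(Z)$ is the zero set of the elements vanishing on $Z$. Choose $Z$ minimal such that this support contains $y$. With $i$ and $s$ as above, the rungs before $s$ vanish at $y$. If also $s(y)=0$, then $y$ is in the support of one of the outer terms of \eqref{e:dev}. The right term is killed by the whole $i$-th ladder, and the left term is excluded by minimality. So $s(y)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
The $\cF_\ba$ are GIT quotients of $\Spec\cR$ by the torus of the grading. A semistable point has a non-zero rung in each ladder. For a point $y$ with the latter property, let $w_i^-(y)$ and $w_i^+(y)$ be the least and the greatest slope of a non-zero rung of the $i$-th ladder. Put $t^\pm(y)=\sum a_iw_i^\pm(y)$, except that $t^+(y)=\infty$ if some automorphic form of positive weight is non-zero at $y$. Since $\cR$ is integral over $A[s_{ij}]$, semistability is tested by monomials in rungs and automorphic forms. Thus
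\[
y\text{ is $D_\ba$-semistable}\iff t^-(y)\le1\le t^+(y).
\]
Over a point $x\in\cF$ we have $t^-=t_\ba(x)$ and $t^+=\infty$, which gives the stable base locus. The rest of (2) follows because $D_\ba$ is a positive combination of $D_{(1+\epsilon)\ba}$ and the ample class $\lambda$.

By Proposition~\ref{p:finite}, $w^-(y)=w(x)$ for some $x\in\cF$. If $t^+(y)<\infty$, the same holds for $w^+(y)$. Indeed, consider the one-parameter subgroup acting on $H^0(m\lambda+\sum p_i\Delta_i)$ with weight $\sum w^+_i(y)p_i-m$. The image of $y$ in $\Spec A[s_{ij}]$ has a limit under it. By finiteness $y$ has a limit $y'$, and $w^-(y')=w^+(y)$. So the semistable locus is locally constant off the stated hyperplanes. Together with (2), this proves (3).

The semistable loci for $(1-\epsilon)\ba$ and $(1+\epsilon)\ba$ are $\{t^-\le1<t^+\}$ and $\{t^-<1\le t^+\}$. Their inclusions in the locus for $\ba$ induce $\pi_\pm$. Their intersection is the union of the non-vanishing loci of the products $\sigma_-\sigma_+\in R(\cF,D_\ba)$ of homogeneous elements $\sigma_\pm\in R(\cF,D_{(1\pm\epsilon)\ba})$ of positive degree. Hence it is the full preimage of an open set $V\subset\cF_\ba$, over which $\pi_\pm$ are isomorphisms.

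The complement of $\pi_-^{-1}V$ is the image of $\{t^-=1<t^+\}$. By Proposition~\ref{p:finite}, it is the union of the strict transforms of the strata $Z$ on which $t_\ba=1$ generically. A monomial in $R(\cF,D_\ba)$ which is non-zero on such a $Z$ involves only rungs whose slopes are the generic values of the $w_i$ on $Z$. By admissibility the image of $Z$ in $\cF_\ba$ has dimension at most $2$, so $Z$ is contracted.

Lastly, a prime divisor on the $\Proj$ of the finitely generated section ring of a big divisor is the strict transform of a prime divisor outside the stable base locus \cite[Lemma~1.6]{HK}. So every prime divisor of $\cF_{(1+\epsilon)\ba}$ meets $\pi_+^{-1}V$. The transform of $\pm\sum a_i\Delta_i$ is $\pi_\pm$-ample, so we have a flip when $\pi_-$ is small.
\end{proof}

\subsection{Poincar\'e series}
Let $\mathscr V$ be a finite union of $\Gamma$-orbits of primitive lattice vectors of negative square, taken up to sign. Let $\Delta$ be the $\QQ$-divisor pulling back to $\sum_{v\in\mathscr V}v^\perp$. For $\ell$ large and even, put
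\[
P_j(z)=\sum_{I\subset\mathscr V,\ |I|=j}\ \prod_{v\in I}(z,v)^{-\ell},\qquad P_0=1.
\]
On a compact subset of the cone over $\cD$ we have $|(z,v)|\ge C\|v\|$, with $C>0$, for all but finitely many $v\in\mathscr V$. So the series converge normally, and $P_j\in H^0(\cF,\ell(j\lambda+\Delta))$. Suppose that $v_1^\perp,\dots,v_k^\perp$ are the hyperplanes through $x$. Multiplying by $\prod(z,v_i)^\ell$, we see that, as sections,
\begin{equation}\label{e:P}
P_0(x)=\dots=P_{k-1}(x)=0,\qquad P_k(x)\ne0.
\end{equation}

\begin{corollary}
Let $\Delta_1,\dots,\Delta_r$ be as above, and suppose that all non-empty intersections of their hyperplanes in $\cD$ have dimension at least $3$. Then Theorem~\ref{t:crit} holds, with $w_i(x)$ the number of hyperplanes of $\Delta_i$ through $x$.
\end{corollary}
\begin{proof}
By \eqref{e:P} and Noetherianity, finitely many $P_j$ form a ladder, and every stratum is the image of an intersection of hyperplanes.
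\end{proof}

When all $a_i=1$, finite generation is due to Looijenga \cite[Corollary~7.5]{Loo03}. The hypothesis fails on the $D$-tower, where $N$ hyperelliptic hyperplanes can meet.

\section{The hyperelliptic and unigonal divisors}\label{s:pos}
\subsection{The missing rung}
Throughout this section $N\ge15$.

\begin{proposition}\label{p:Phi}
For sufficiently divisible $\ell$ there is a section $\Phi$ of $\ell((N-14)\lambda+\Delta_h)$ which vanishes at a point $x\in H_h^{(N-13)}$ if and only if $x$ is orthogonal to a characteristic vector of square $10-N$.
\end{proposition}

We first find a rational section with this property. Products of this kind occur in \cite{Bor98,Yos}, and for $N\le17$ the resulting relation is the one named after Gritsenko in \cite[\S3.1]{LO19}.

\begin{lemma}\label{l:Psi}
For sufficiently divisible $\ell$ there is a rational section $\Psi$ of $\ell((N-14)\lambda+\Delta_h)$ whose divisor on $\cD$ is
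\[
2^{13-N}\ell\sum_{\pm\chi,\ \chi^2=10-N}\chi^\perp\ +\sum_{\pm\chi,\ 0<-\chi^2\le N-18}n_\chi\chi^\perp,
\]
where $\chi$ runs over characteristic vectors and $n_\chi\in\ZZ$.
\end{lemma}
\begin{proof}
Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants, let $\eta$ be the Dedekind function, and let $q=e^{\pi i\tau}$. Put
\[
(\phi_2,\phi_3,\phi_4)=\eta^{-12}\,(\theta_2^{14-N},\,-\theta_3^{14-N},\,\theta_4^{14-N}).
\]
Choose $n>4$ with $n\equiv2-N\pmod8$. Under $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$ this triple transforms like $(\theta_2^n,\theta_3^n,\theta_4^n)$, but with weight $1-N/2$. The even sublattice of the positive definite lattice $\ZZ^n$ has the same discriminant form as $\Lambda$, and its cosets have theta series $(\theta_3^n\pm\theta_4^n)/2$, $\theta_2^n/2$, $\theta_2^n/2$. Hence
\begin{gather*}
F_0=\tfrac12(\phi_3+\phi_4)=2(N-14)+O(q^2),\qquad F_\xi=\tfrac12(\phi_3-\phi_4)=-q^{-1}+O(q),\\
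F_\zeta=F_{\zeta'}=\tfrac12\phi_2=2^{13-N}q^{(10-N)/4}(1+O(q^2))
\end{gather*}
is a weakly holomorphic form of weight $1-N/2$ for the Weil representation of $\Lambda$. It has rational coefficients and is fixed by $\Gamma$.

Apply \cite[Theorem~13.3]{Bor98} to $\ell F$. We get a meromorphic automorphic form whose weight is half the constant term of $\ell F_0$. Each pair $\pm v\in\Lambda^\vee$ with $v^2<0$ contributes $v^\perp$ to its divisor, with multiplicity the coefficient of $q^{v^2}$ in $\ell F_{[v]}$. The multiplier has finite order, so it is trivial for $\ell$ divisible enough. The term $-q^{-1}$ gives the poles along $\Delta_h$, and the lemma follows.
\end{proof}

We will use the following case of Grothendieck's finiteness theorem \cite[Exp.~VIII, \S2]{SGA2}. If $Y$ is a normal affine variety and $V\subset Y$ is open, with complement of codimension at least $3$, then $H^1(V,\cO)$ is a finite $\cO(Y)$-module.

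\begin{proof}[Proof of Proposition~\ref{p:Phi}]
Let $B\subset\widehat\cF(N)$ be the cone over $H_h^{(N-13)}$. By \eqref{e:P}, it is the common zero set of the Poincar\'e series $P_0,\dots,P_{N-14}$ of $\Delta_h$. Let $B'\subset\widehat\cF(N)$ be the union of the divisors defined by characteristic vectors with $0<-\chi^2\le N-18$. By Lemma~\ref{l:lat}(1), $B\cap B'=\varnothing$. So it suffices to find a regular section which agrees on $B$ with a power of $\Psi$.

Let $\cL$ be the pull-back of $\cO(\ell\Delta_h)$ to $\widehat\cF(N)$. Sections of its powers are functions on the total space $T$ of $\cL^{-1}$, a normal variety of dimension $N+2$. Let $Y$ be the normalization of $\Spec A[P_0,\dots,P_{N-14}]$. There is a birational morphism $T\to Y$ over $\Spec A$, equivariant for both gradings. It is an isomorphism over $\widehat\cF(N)\setminus B$, where the $P_j$ generate $\cL$. It contracts each fiber of $T$ over $B$ to a point.

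Let $V_1,V_2\subset Y$ be the preimages of $\widehat\cF(N)\setminus B$ and $\widehat\cF(N)\setminus B'$. Since $Y$ is finite over $\Spec A\times\mathbb A^{N-13}$, the complement of $V_1\cup V_2$ has dimension at most $2+(N-13)$, hence codimension at least $13$. So $H^1(V_1\cup V_2,\cO)$ is a Noetherian $\cO(Y)$-module. By Mayer--Vietoris, so is
\[
\cO(V_1\cap V_2)/(\cO(V_1)+\cO(V_2)).
\]
The powers of $\Psi$ are regular on $V_1\cap V_2$. Therefore, for some $n\ge1$,
\[
\Psi^n=\sum_{0<j<n}\alpha_j\Psi^j+\Phi+\Phi',\qquad \alpha_j\in\cO(Y),\quad\Phi\in\cO(V_1),\quad\Phi'\in\cO(V_2).
\]
We may assume that all terms are bihomogeneous of the degree of $\Psi^n$. Pull back to $T$. Then $\Phi$ is regular off $B$ by construction, and off $B'$ by the equation, so it is a global section. The functions $\alpha_j$ and $\Phi'$ have positive degree along the fibers of $T$ and are constant on the fibers over $B$, so they vanish there. Thus $\Phi=\Psi^n$ on $B$. Replace $\ell$ by $n\ell$.
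\end{proof}

\subsection{Proof of Theorem A, and the centers}\label{ss:proofA}
Consider the sequence
\begin{equation}\label{e:ladder}
P_0,\ \dots,\ P_{N-14},\ \Phi,\ P_{N-13},\ P_{N-12},\ P_{N-11},\ P_{N-10}.
\end{equation}
If $k(x)\le N-10$ then $P_{k(x)}(x)\neq0$. If $k(x)>N-10$ then $\Phi(x)\ne0$, by Lemma~\ref{l:lat}(1). So \eqref{e:ladder} is a ladder for $\Delta_h$, and
\[
w_h(x)=\begin{cases}k(x)&\text{if $k(x)\le N-14$, or $x\perp\chi$ for a characteristic $\chi$ with $\chi^2=10-N$,}\\ N-14&\text{otherwise.}\end{cases}
\]
Each step in the construction of a stratum lowers the dimension by one and uses up a rung. There are $N-8$ rungs, without common zeros, so all strata have dimension at least $9$. Hence the ladder is admissible.

Let $Z_k$ be the closure of $\{w_h=k\}$. For $1\le k\le N-14$ we have $Z_k=H_h^{(k)}$. If $w_h(x)=k\ge N-13$, then in Lemma~\ref{l:lat}(1) all $n_i=\pm1$, and $(\chi')^2=k+10-N\in\{-3,-2,0\}$. In the first two cases $\chi'$ defines a unigonal hyperplane for $I_{2,N-k}$. In the last one $\langle e_1,\dots,e_k\rangle^\perp\cong\mathrm{II}_{2,10}$. Conversely, a very general point orthogonal to such $e_1,\dots,e_k,\chi'$ has $w_h=k$. Therefore
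\[
Z_{N-13}=f_{13,N}(H_u(13)),\quad Z_{N-12}=f_{12,N}(H_u(12)),\quad Z_{N-11}=\varnothing,\quad Z_{N-10}=f_{11,N}(H_u(11)).
\]
So the non-zero values of $w_h$ form the set $J_N$, and Theorem~\ref{t:crit} gives Item (1).

We turn to Item (2), where $N\ge19$. If $d\le3$, the Poincar\'e series $P_0,\dots,P_4$ of $\Delta_u$ form a ladder with $w_u=u$, by Lemma~\ref{l:lat}(2).

If $d=4$, the group $O^+(\Lambda)$ permutes $\xi,\zeta,\zeta'$ transitively \cite[\S\S1.1--1.2]{LO19}, and the unigonal arrangement is the union of the two other translates of the hyperelliptic one. Let $\Phi_\zeta,\Phi_{\zeta'}$ be the corresponding translates of the meromorphic form $\Phi$. Their sum is a $\Gamma$-invariant section of $\ell((N-14)\lambda+\Delta_u)$. Form the sequence \eqref{e:ladder} with this sum and the Poincar\'e series of $\Delta_u$. If $u(x)\ge N-13\ge9$, then by Lemma~\ref{l:lat}(3) all unigonal hyperplanes through $x$ belong to one coset, say $\zeta$. The summand $\Phi_{\zeta'}$ has no pole at $x$, so it contributes zero to the value of the section. Thus we get a ladder. Off $H_h$ the function $w_u$ takes the values that $w_h$ takes off $H_u$, and on $H_h$ we have $w_u=u$.

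In both cases, a stratum not contained in $H_h\cap H_u$ is obtained from a single ladder, so it has dimension at least $9$. A stratum in $H_h\cap H_u$ with general point $x$ has codimension at most $k(x)+u(x)\le12$. Hence the two ladders are admissible. Each pair $(k,0)$ with $k\in J_N$ is a value of $(w_h,w_u)$: take a general point of $\im f_{N-k,N}$ if $k\le N-14$, and of $Z_k$ otherwise, noting that then $k>d$. The values on $H_u$ are given by Lemma~\ref{l:lat} and the previous paragraph. Theorem~\ref{t:crit} now gives Item (2). It also shows that the stable base locus is $\{aw_h+bw_u>1\}$, and that the center at $(a,b)$ is the strict transform of $\{aw_h+bw_u=1\}$. \qed

\begin{remark}
On the ray $\lambda+\beta\Delta(N)$ the walls are $\beta=1/k$, $k\in J_N$. For $k=1$ the support of $\Delta(N)$ is contracted. For $k\ge2$ there is a flip with center $Z_k$, with one exception. If $d=2$, the component $H_h\cap H_u$ of $Z_2$ has $(w_h,w_u)=(2,2)$, so it is flipped at $\beta=1/4$, and the center at $\beta=1/2$ is $\im f_{N-2,N}$. In view of the description of $H_h^{(k)}$ in \cite[\S1.7]{LO19}, this is the prediction of Laza and O'Grady.
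\end{remark}

\section{The nodal divisor}\label{s:neg}
In Subsections~\ref{ss:cusp}--\ref{ss:proofB}, $N$ and $\Delta$ are as in Theorem B, and $R=R(\cF(N),\lambda+\Delta)$.

\subsection{Valuations at a cusp}\label{ss:cusp}
Write $L=U\oplus K$ with $K=I_{1,N-1}$. Let $f,f'$ be the standard basis of $U$, and let $\cC\subset K_\RR$ be the positive cone. The map $z\mapsto f'+z-\frac12z^2f$ identifies $K_\RR+i\cC$ with $\cD$ and trivializes $\lambda$. The stabilizer of the cusp $\ZZ f$ acts through $O^+(K)$ and the translations by even vectors of $K$. Put $\be^\kappa=\exp(2\pi i(\kappa,z))$, and fix a Euclidean norm on $K_\RR$.

Call a Fourier series $\varphi=\sum c_\kappa\be^\kappa$, with $\kappa\in\frac12K$, \emph{tame} if for each compact $B\subset\cC$ and each $t\in\RR$ only finitely many of its exponents satisfy $\min_{y\in B}(\kappa,y)\le t$. For $x\in\cC$, the formula
\[
v_x(\varphi)=\min\{(\kappa,x)\mid c_\kappa\ne0\}
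\]
defines a valuation on the ring of tame series, hence on its fraction field. Holomorphic germs at the cusp have exponents in $\overline\cC$, so they are tame and satisfy $v_x\ge0$. A non-zero homogeneous $s\in R$ is a quotient of two automorphic forms. So $x\mapsto v_x(s)$ is $O^+(K)$-invariant, and it is locally a difference of two minima of finitely many rational linear forms.

The \emph{roots} of $K$ will be its non-characteristic vectors of square $-2$, together with the vectors of square $-1$ if $N\le22$. For a root $\alpha$, the hyperplanes $(\alpha,z)\in\ZZ$ lie over the support of $\Delta$. Let $W$ be the Weyl group, $Q\subset\overline\cC$ a closed chamber, and $G$ its stabilizer, so that $O^+(K)=W\rtimes G$. Positive roots are those which are non-negative on $Q$. An isotropic ray $\RR_{>0}u$ is a \emph{root cusp} if the roots orthogonal to $u$ span $u^\perp$. Let $\Omega(Q)$ be the set of isotropic rays of $Q$ which are not root cusps.

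\begin{proposition}\label{p:exp}
Let $\mu\in K_\QQ$ be positive on $\Omega(Q)$, and let $x\in Q\cap\cC$ satisfy $(\mu,x)<0$. Then $v_x(s)<0$ for some homogeneous $s\in R$.
\end{proposition}

\begin{lemma}\label{l:compact}
The set $\Omega(Q)$ is compact. It contains every limit ray of a sequence of distinct simple roots, and of a sequence of distinct points of $Gy$, for $y\in K$ interior to $Q$.
\end{lemma}
\begin{proof}
Distinct simple roots have non-negative product, so all the limits in question are isotropic rays of $Q$. Let $u\in K\cap Q$ span a root cusp. The simple roots $\beta\perp u$ are finite in number, they form a union of affine diagrams spanning $u^\perp$, and $u$ is a combination of them with all coefficients positive. Choose an isotropic $u'$ with $(u,u')=1$. Let $w=pu+qu'+w_0$, with $w_0\perp u,u'$, be non-negative on these $\beta$. Then $0\le(w,\beta)\le Cq$, so $\|w_0\|\le C'q$. Now $w^2=2pq+w_0^2$. If $w$ is isotropic and not proportional to $u$, then $q>0$. If $w$ is a lattice vector of fixed non-zero square, then $q\ge1$. In both cases $|p|\le C''q$. So the rays of such vectors stay away from $u$, which proves both assertions.
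\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:exp}]
We use orbit sums modeled on the Weyl--Kac formula \cite{Kac}. We may assume that $\mu\in K$. Put $\langle\kappa,\alpha\rangle=-2(\kappa,\alpha)/\alpha^2$. By Lemma~\ref{l:compact}, $(\mu,\alpha)>0$ for all but finitely many simple roots. Choose an even $m>0$ such that $\langle\mu,\alpha\rangle+m\ge0$ for all simple $\alpha$. The same then holds for every element of $G\mu$.

The product $\Theta=\prod_{\alpha>0}(1-\be^\alpha)$ converges on the tube domain. It is tame, and $v_x(\Theta)=0$. The rule $\gamma(\be^\kappa\Theta^{-m})=\be^{\gamma*\kappa}\Theta^{-m}$ defines an affine action of $O^+(K)$ on $K$. Here $G$ acts linearly, and the reflection in a simple root $\alpha$ acts by $\kappa\mapsto\kappa+(\langle\kappa,\alpha\rangle+m)\alpha$. By induction on length in $W$, every $\kappa$ in the orbit $O^+(K)*\mu$ is the sum of an element of $G\mu$ and of positive roots.

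Let $y\in K$ be interior to $Q$. We claim that there are $c_1,c_2>0$ with
\begin{equation}\label{e:growth}
(\kappa,y)\ge c_1\|\kappa\|-c_2\qquad\text{for all }\kappa\in O^+(K)*\mu.
\end{equation}
Such an estimate holds for sums of positive roots, because they are non-negative on a neighborhood of $y$. It holds for $\gamma\mu$, $\gamma\in G$, because $(\gamma\mu,y)=(\mu,\gamma^{-1}y)$ grows linearly with $\|\gamma^{-1}y\|$ by Lemma~\ref{l:compact}, while the operator norm of $\gamma$ is at most a constant times $(y,\gamma^{-1}y)$. This proves the claim. By invariance and convexity, \eqref{e:growth} holds locally uniformly for all $y\in\cC$.

Hence $\vartheta=\sum_{\kappa\in O^+(K)*\mu}\be^\kappa$ converges and is tame. The function $h=\vartheta/\Theta^m$ is invariant under the stabilizer of the cusp, and $v_x(h)\le(\mu,x)<0$. The boundary of $\cF(N)^*$ has codimension at least $2$, so $h$ is an analytic germ at the cusp of the reflexive sheaf $\cO_{\cF(N)^*}(m'\Delta)$, for some $m'$. For large divisible $n\ge m'$, the sheaf $\cO(n\lambda+m'\Delta)$ is generated by its global sections, and these lie in $R$. So $h=\sum\varphi_js_j$, with $\varphi_j$ holomorphic germs and $s_j\in R$ homogeneous. Some $v_x(s_j)$ is negative.
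\end{proof}

\subsection{A Salem isometry of $I_{1,20}$}
Let $K'=I_{1,20}$. This is the lattice $K$ for $N=21$, and its roots are all vectors of square $-1$ or $-2$.

\begin{proposition}\label{p:salem}
There are a chamber $Q'$ of $K'$, an isometry $g\in O^+(K')$ preserving it, a rational subspace $M$ of signature $(1,3)$, and a vector $\mu_0\in M^\perp$, with the following properties.
\begin{enumerate}
\item The isometry $g$ is the identity on $M^\perp$. Its characteristic polynomial on $M$ is irreducible over $\QQ$, with two real roots $\tau^{\pm1}$, $\tau>1$, and two roots on the unit circle.
\item Let $x^\pm$ be eigenvectors for $\tau^{\pm1}$ in the closed positive cone. Then $\mu_0$ is positive on every ray of $\Omega(Q')$ other than those of $x^\pm$.
\end{enumerate}
\end{proposition}

We recall a result of Borcherds \cite[\S8, Example~5]{Bor87}, in the form given by Dolgachev and Kond\=o \cite[\S3]{DK}. Let $S=U\oplus D_{20}$. The reflections in the $(-2)$-vectors of $S$ and the $(-1)$-vectors of $S^\vee$ have a fundamental polyhedron $\Pi$ of finite volume. It has $42$ simple roots of square $-2$ and $168$ of square $-1$. The latter are indexed by the hyperovals $O\subset\mathbb P^2(\FF_4)$, i.e.\ the sets of six points no three of which are collinear. They are
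\[
e_O=l-\tfrac12\sum_{p\in O}E_p,
\]
where $l\in\Pi$ and the $E_p$ are pairwise orthogonal, $l^2=2$ and $E_p^2=-2$. Thus $(l,e_O)=2$ and $2(e_O,e_{O'})=4-|O\cap O'|$. Distinct hyperovals share at most three points, so $(e_O,e_{O'})\ge\frac12$ for $O\ne O'$. The product is an integer exactly when $e_O,e_{O'}$ lie in the same one of the three non-zero classes of $S^\vee/S$.

Let $W'$ be generated by the reflections in the $e_O$. It preserves the chamber $\Pi'\supset\Pi$ of the $(-2)$-vectors of $S$, since each generator fixes an interior point of $\Pi'$.

\subsubsection*{A pentagon of hyperovals}
Write $\FF_4=\{0,1,\omega,\bar\omega\}$. Let $O_i$ consist of the conic $z^2=q_i(x,y)$ and its nucleus $(0:0:1)$, where the $q_i$ and their values are as follows:
\[
\begin{array}{l|ccccc}
&(1,0)&(0,1)&(1,1)&(1,\omega)&(1,\bar\omega)\\\hline
q_0=xy&0&0&1&\omega&\bar\omega\\
q_1=x^2+\omega xy&1&0&\bar\omega&\omega&0\\
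q_2=x^2+xy+y^2&1&1&1&0&0\\
q_3=\bar\omega x^2+\omega xy+y^2&\bar\omega&1&0&\bar\omega&0\\
q_4=\bar\omega xy+\bar\omega y^2&0&\bar\omega&0&\bar\omega&\bar\omega
\end{array}
\]
Put $e_i=e_{O_i}$, with indices modulo $5$. Then
\[
(m_{ij}):=(2(e_i,e_j))=\begin{pmatrix}-2&1&2&3&1\\1&-2&1&2&3\\2&1&-2&1&3\\3&2&1&-2&1\\1&3&3&1&-2\end{pmatrix},
\]
of determinant $560$ and signature $(1,4)$. Let
\[
\mu_0=3e_0+4e_1+4e_2+3e_3+5e_4-5l.
\]
We have
\begin{equation}\label{e:mu}
(\mu_0,e_i)=0\ \text{ for all } i,\qquad(\mu_0,e_O)>0\ \text{ for all other }O.
\end{equation}
The equalities are read off from the matrix. Consecutive $e_i$ lie in different classes of $S^\vee/S$, so all three classes occur in the pentagon. Hence any other $e_O$ has product at least $1$ with some $e_i$, and $(\mu_0,e_O)\ge\frac{19}2+\frac32-10>0$.

The lattice $S+\ZZ e_0$ is unimodular, so we may identify $K'$ with the orthogonal complement of $e_0$ in it. A $(-2)$-vector of $S$ has the form $\alpha+ne_0$, with $\alpha\in K'$ and $\alpha^2=n^2-2$, and all roots $\alpha$ of $K'$ arise in this way. Hence $Q':=\Pi'\cap e_0^\perp$ is a chamber of $K'$.

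Let $s_i$ be the reflection in $e_i$, and let $r_i=s_{i+1}s_i$. Then $r_ie_{i+1}=e_i$ and $r_ie_i=-e_i-e_{i+1}$. Following Brink's description of centralizers of reflections \cite{Bri}, we put
\[
g=r_0r_1r_2r_3r_4,\qquad M=\langle e_0,\dots,e_4\rangle_\QQ\cap e_0^\perp.
\]
Then $g\in W'$ fixes $e_0$, so it preserves $K'$ and $Q'$.

\begin{proof}[Proof of Proposition~\ref{p:salem}(1)]
Clearly $g$ is the identity on $M^\perp$. On the span of the pentagon use the coordinates $x_j=(x,e_j)$. The isometry $r_i^{-1}$ maps $\{x_i=0\}$ to $\{x_{i+1}=0\}$. In the coordinates $(x_{i+1},\dots,x_{i+4})$ and $(x_{i+2},\dots,x_{i+5})$ it is
\[
(t,y_1,y_2,y_3)\mapsto(y_1+n_1t,\ y_2+n_2t,\ y_3+n_3t,\ -t),\qquad n_j=m_{i,i+1+j}+m_{i+1,i+1+j}.
\]
For $i=0,\dots,4$ the triples $(n_1,n_2,n_3)$ are $(3,5,4)$, $(3,6,3)$, $(4,5,3)$, $(4,5,4)$, $(4,5,4)$. Composing,
\[
g^{-1}|_M=\begin{pmatrix}1989&458&107&21\\2248&519&120&24\\1482&342&80&15\\-390&-90&-21&-4\end{pmatrix}.
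\]
The characteristic polynomial is $X^4-2584X^3+4046X^2-2584X+1$. In the variable $Y=X+X^{-1}$ it becomes $Y^2-2584Y+4044$. This has one root greater than $2$, and one strictly between $1$ and $2$, which is therefore irrational. The latter gives two non-real roots of modulus one and of degree $4$ over $\QQ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:salem}(2)]
Let $u$ span a ray of $\Omega(Q')$. We first show that every element of $W'u$ is a non-negative combination of the $e_O$; compare the imaginary cone in \cite[Ch.~5]{Kac}.

Suppose that infinitely many positive roots of $W'$ are negative on $u$. A limit ray of these roots lies in the closed positive cone and has non-positive product with $u$, so it is the ray of $u$. Thus $u$ lies in the cone spanned by the $e_O$, and the same argument applies to its translates.

Otherwise $W'u$ contains a vector $u_0\in\Pi$. Since $\Pi$ has finite volume, the simple roots orthogonal to $u_0$ form a union of affine diagrams spanning $u_0^\perp$. If each component contained a $(-2)$-vector, the $(-2)$-vectors orthogonal to $u$ would span $u^\perp$. Their projections to $K'$ are orthogonal to $u$, so they have square $n^2-2\le0$ and are roots. Then $u$ would be a root cusp of $K'$. So some component consists of vectors $e_O$, and $u_0$ is a positive combination of them. For $w\in W'$, the vector $wu_0-u_0$ is a non-negative combination of the $e_O$, because $u_0\in\Pi$. This proves the claim.

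By \eqref{e:mu}, $(\mu_0,u)\ge0$. Suppose that equality holds and that $u$ is not proportional to $x^\pm$. The $s_i$ fix $\mu_0$. So $u$ and all its translates under $\langle s_0,\dots,s_4\rangle$ are non-negative combinations of $e_0,\dots,e_4$.

Define $w_n$, for $n\in\ZZ$, by $w_0=1$ and $w_{n+1}=w_nr_n$. Then $w_ne_n=e_0$ and $w_{n+5}=gw_n$. Put $\beta_n=w_ne_{n+1}$. We have $\beta_{n-1}=-w_n(e_{n-1}+e_n)$, so
\[
y_n:=\beta_n-\beta_{n-1}=w_n(e_{n-1}+e_n+e_{n+1}).
\]
This vector lies in the open positive cone of $M_\RR$, and $y_{n+5}=gy_n$. As $(u,x^\pm)>0$, we get $(u,y_n)\to+\infty$ for $|n|\to\infty$. Hence there is an $n$ with $(u,\beta_{n-1})\le0\le(u,\beta_n)$.

Put $u_1=w_n^{-1}u$. Then $(u_1,e_n)=0$ and $(u_1,e_{n\pm1})\ge0$. Also $(u_1,e_{n\pm2})\ge0$, because $e_n+e_{n\pm2}$ lies in the closed positive cone. Finally $(u_1,e_O)\ge0$ for the other $O$, because $u_1$ is a non-negative combination of the $e_i$. Since $u_1\in\Pi'$, it follows that $u_1\in\Pi$.

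As $u_1^2=0$, the $e_i$ which occur in $u_1$ are orthogonal to it, and they form a component of its affine diagram. No two vectors $e_O$ are orthogonal. So this component is a complete graph containing $e_n$, and all other components consist of $(-2)$-vectors. The pentagon contains no $\widetilde A_2$, so the component is $\widetilde A_1$. The other components therefore span $\{u_1,e_n\}^\perp$. Applying $w_n$, we find that $u$ is a root cusp of $K'$, a contradiction.
\end{proof}

\subsection{Proof of Theorem B}\label{ss:proofB}
Write $K=K'\oplus K''$ with $K''=(-1)^{N-21}$, and extend $g$ by the identity. The roots of $K$ in $K''$ span $K''_\RR$. The other roots of $K$ cut out on the positive cone of $K'$ exactly the mirrors of the roots of $K'$. (For $N\geq23$, a $(-1)$-vector of $K'$ is the projection of its sum with a $(-1)$-vector of $K''$.) So there is a chamber $Q$ with $Q\cap K'_\RR=Q'$. The sum $\rho$ of the positive roots in $K''$ is non-negative on $Q$, and vanishes there exactly on $Q'$. A root cusp of $K'$ is a root cusp of $K$, so the rays of $\Omega(Q)$ on which $\rho$ vanishes lie in $\Omega(Q')$.

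The rays of $x^\pm$ are limits of $g$-orbits in $Q'$. Hence $Q'$ contains the \emph{axis} $\RR_{>0}x^++\RR_{>0}x^-$.

\begin{lemma}\label{l:axis}
If $x$ lies on the axis, then $v_x(s)\ge0$ for every homogeneous $s\in R$.
\end{lemma}
\begin{proof}
Let $v=nf'+\alpha+n'f$, with $\alpha\in K$, define a hyperplane of $\Delta$, so that $v^2\ge-7$. If $n\ne0$, its equation is $(z-\alpha/n)^2=v^2/n^2$, which forces $(\im z)^2\le7$. If $n=0$, it lies over $\alpha^\perp\subset\cC$.

None of these $\alpha$ changes sign on the axis. Indeed, if one did, its component in $K'$ would have negative square. If $\alpha^2\ge-2$, that component is a root of $K'$, which has constant sign on $Q'$. Otherwise $b>0$, so $N\ge26$, and $\alpha$ is characteristic of square $-d$. Its coordinates in $K''$ are odd, so $d>N-21$. This is impossible, since $N-d\ge26$.

Thus the axis lies in the closure of a component $\cC_0$ of the complement of the $\alpha^\perp$ in $\cC$. The function $s\neq0$ is holomorphic on the tube over the convex set $\{y\in\cC_0\mid y^2>7\}$. So the average $\mathscr N(y)$ of $\log|s|$ over the compact torus $\im z=y$ is convex there. For a dense open set of $y$, the numerator and denominator of $s$ have a single leading exponent, and then $\mathscr N(ty)/t\to-2\pi v_y(s)$ as $t\to\infty$. By continuity, $y\mapsto v_y(s)$ is concave on $\overline{\cC_0}\cap\cC$. It is also homogeneous and $g$-invariant. Since $gx+g^{-1}x=(\tau+\tau^{-1})x$,
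\[
(\tau+\tau^{-1})\,v_x(s)\ \ge\ v_{gx}(s)+v_{g^{-1}x}(s)=2v_x(s).
\]
As $\tau+\tau^{-1}>2$, the lemma follows.
\end{proof}

Suppose that $R$ is generated by non-zero homogeneous elements $\sigma_1,\dots,\sigma_n$. By irreducibility of the characteristic polynomial, no rational hyperplane of $M_\RR$ contains the axis. Choose $x$ on the axis outside all such hyperplanes. Near $x$, each function $y\mapsto v_y(\sigma_j)$ restricts to a rational linear form on $M_\RR$. By Lemma~\ref{l:axis}, this form is either zero or positive at $x$. Likewise every mirror through $x$ contains $M$. So there is a neighborhood $V$ of $x$ in $M_\RR$ such that
\begin{equation}\label{e:V}
V\subset Q\cap\cC,\qquad v_y(s)\ge0\ \text{ for all $y\in V$ and all homogeneous $s\in R$.}
\end{equation}

Let $E\subset M_\RR$ be the negative definite plane orthogonal to $x^\pm$, and let $|u|_E$ be the length of the projection of $u$ to $E$. The group $\langle g\rangle$ acts cocompactly on the sphere of isotropic rays of $K'_\RR$ with $x^\pm$ removed, hence on its closed subset $\Omega(Q')\setminus\{x^\pm\}$. By Proposition~\ref{p:salem}, the function $|u|_E/(\mu_0,u)$ is continuous and $g$-invariant on that subset, so it is bounded. Therefore $\mu_0+\nu$ is non-negative on $\Omega(Q')$ for a small non-zero $\nu\in E$.

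Choose $\epsilon>0$ with $y=x+\epsilon\nu\in V$. Then $(\mu_0+\nu,y)=\epsilon\nu^2<0$. Adding a small vector of the positive cone of $K'$ to $\mu_0+\nu$, we get $\mu_1\in K'_\QQ$ which is positive on $\Omega(Q')$ and negative on $y$. By compactness of $\Omega(Q)$, the vector $\mu=\mu_1+t\rho$ is positive on $\Omega(Q)$ for large rational $t$, and $(\mu,y)=(\mu_1,y)<0$. Proposition~\ref{p:exp} now contradicts \eqref{e:V}. \qed

\subsection{Proof of Corollary C}
Item (1), and the failure of the property in (2) for $N\ge21$, follow from Theorems A and B.

Let $N\le20$, and let $B$ be the closure in $\cF(N)^*$ of the reduced branch divisor. The pair $(\cF(N)^*,\frac12B)$ is log canonical, and klt along $\cF(N)$ \cite{Ale}. Since $N\le20$, the first Borcherds relation of \cite[\S3.1]{LO19} gives an effective divisor $B_1$ with the same support as $B$, which is $\QQ$-linearly equivalent to a multiple of $\lambda$. In particular $B_1$ is $\QQ$-Cartier on $\cF(N)^*$.

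The divisor $B$ contains the boundary. Indeed, every boundary point lies in the closure of the boundary curve of a primitive isotropic plane $J\subset L$. The lattice $J^\perp/J$ is definite and unimodular of rank at most $18$, so it has a vector of square $-1$ or $-2$ \cite[Ch.~16]{CS}. A lift of this vector defines a reflection in $\Gamma$ whose mirror contains $J$.

Hence $(\cF(N)^*,\frac12B-\delta B_1)$ is klt for small $\delta>0$. On a klt pair, the sheaf of algebras $\bigoplus_{m\ge0}\cO(m\Delta)$ is finitely generated for every Weil $\QQ$-divisor $\Delta$; this is a standard consequence of \cite{BCHM}. Its relative $\Proj$ is a small modification of $\cF(N)^*$, on which $\lambda+\epsilon\Delta$ is ample for small $\epsilon>0$. The section ring of this ample divisor is $R(\cF(N),\lambda+\epsilon\Delta)$. \qed

\end{document}
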